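# The exact growth of solutions of the first Painlevé hierarchy and of the (p,q) string equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shimomura's 2004 conjecture that every meromorphic solution of the $n$-th member of the first Painlevé hierarchy has order $(2n+3)/(n+1)$. More generally, for every meromorphic solution of the string equation $[L,P]=1$ with coprime orders $p,q\ge2$, the tau function has order $2(p+q)/(p+q-1)$ and its zeros have a nonzero limiting distribution. No genericity assumption is made.

## 1. Introduction

### Known results

Let $\partial=d/dx$, and let $\mathcal R_n[u]$ be the coefficient of $\partial^{-1}$ in $(\partial^2+u)^{n+1/2}$. The $n$-th member of the first Painlevé hierarchy is the equation of order $2n$
$$\mathcal R_n[u]+\sum_{l=0}^{n-1}t_l\mathcal R_l[u]+\frac x2=0,\qquad t_l\in\mathbb C.\tag{1.1}$$

For $n=1$ this is the first Painlevé equation, whose solutions have order $5/2$. The upper bound $T(r,u)=O(r^{5/2})$ for the Nevanlinna characteristic goes back to Boutroux and was proved by Shimomura [S1] and Steinmetz [St1]; see also [St2]. Kitaev [K] obtained elliptic asymptotics.

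For general $n$ and $t_l=0$, Shimomura showed that the solutions are meromorphic [S0] and have order at least $(2n+3)/(n+1)$ [S2]. The conjecture of [S2] is that this is the exact order.

For $n\ge2$, and for higher string equations, asymptotics are known for special solutions in special directions; see for example [C], [GKK], [H]. To my knowledge, even finiteness of the order of a general solution was open.

### New results

Fix coprime integers $p,q\ge2$ and put
$$N=p+q,\qquad \rho=\frac{2N}{N-1},\qquad \langle x\rangle=(1+|x|)^{1/(N-1)}.$$
Douglas's string equation [D] is
$$[L,P]=1,\qquad L=\partial^p+\sum_{i=2}^pu_i\partial^{p-i},\qquad P=\partial^q+\sum_{i=1}^qv_i\partial^{q-i}.\tag{1.2}$$

**Theorem 1.** *Let $(L,P)$ solve (1.2) with coefficients meromorphic in $\mathbb C$, and let $\mathcal P$ be the set of their poles.*

**(a)** *There is a constant $C$ with $|u_i(x)|\le C\big(\langle x\rangle+\operatorname{dist}(x,\mathcal P)^{-1}\big)^i$.*

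**(b)** *Let $x_j\to\infty$ and $x_j/|x_j|\to\xi$. After the rescaling $x=x_j+z/\langle x_j\rangle$, a subsequence of the pairs converges, off a discrete set, to a commuting pair. For the given solution, the spectral curve of the limit depends only on $\xi$, and depends continuously on $\xi$.*

**(c)** *There is an entire function $\tau$ with zero set $\mathcal P$ and $u_2=p(\log\tau)''$. There is a subharmonic $C^1$ function $V$, positively homogeneous of degree $\rho$, such that*
$$r^{-\rho}\log|\tau(r\,\cdot)|\to V\quad\text{in }L^1_{\rm loc}(\mathbb C)\text{ as }r\to\infty .$$
*The correspondingly rescaled zero measures converge to $\Delta V/2\pi$. The number $Z(r)$ of zeros in $|x|\le r$, with multiplicity, satisfies*
$$Z(r)\sim c\,r^\rho,\qquad 0<c<\infty .$$

**(d)** *$T(r,u_2)\asymp r^\rho$, and $T(r,u_i)=O(r^\rho)$ for all $i$.*

**Theorem 2.** *Every meromorphic solution of (1.1) satisfies*
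$$T(r,u)\asymp r^{(2n+3)/(n+1)}.$$
*In particular, Shimomura's conjecture holds. For fixed $n$, only finitely many functions $V$, hence finitely many constants $c$, occur as the solution and the $t_l$ vary.*

### Method and credits

The scheme resembles that of Shimomura's work [S3] on the error term for the first Painlevé equation. He writes the equation as a fast motion on a curve coupled to a slow drift of that curve. He then feeds a crude isomonodromic estimate into this system and iterates until the estimate is sharp.

Our argument concerns the size of the solution rather than an error term. The crude estimate, which was not available for higher equations, is Proposition 4.1. The iteration is in Section 5.

Rescaling is used as by Zalcman and Steinmetz [St1, St2]. Viewing a WKB limit as a map into an asymptotic cone is due to Katzarkov, Noll, Pandit and Simpson [KNPS]. The convexity argument applied to that map is the usual one from the Gromov–Schoen theory of harmonic maps.

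Apart from classical analysis, we use two published inputs.

**(SW)** [SW, Theorem 6.10]. If an operator $L$ of the form in (1.2), with coefficients analytic near a point, commutes with an operator of order prime to $p$, then its coefficients extend meromorphically to $\mathbb C$.

**(CAT)** [BH, Chapters II.1–3, II.9, II.10].

- A complete CAT(0) space is uniquely geodesic. Its distance is jointly convex, and the distance to a closed convex subset is convex.
- Its asymptotic cones are complete CAT(0) spaces.
- So is its *Tits cone*: the space of constant-speed geodesic rays (speed zero allowed) with distance $\lim_{t\to\infty}d(\gamma(t),\gamma'(t))/t$, where rays at distance zero are identified.
- The symmetric space $U(p)\backslash GL_p(\mathbb C)$ is complete CAT(0).

## 2. Fast and slow variables

In this section $[L,P]=h$ is any constant. Give $u_i^{(l)}$ and $v_i^{(l)}$ weight $i+l$. The **state** $w$ is the vector consisting of $v_1$ and all $u_i^{(l)},v_i^{(l)}$ with $i\ge2$ and $i+l\le N-1$. Its **size** is
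$$\sigma(w)=\max_\beta|w_\beta|^{1/\operatorname{wt}(w_\beta)}.$$

**Lemma 2.1.**

1. *We have $w'=f(w)+hf_0$, where the polynomial map $f$ and the vector $f_0$ depend only on $p,q$.*
2. *The $v_i$ are differential polynomials in the $u_i$ with constant coefficients.*

*Proof.* (1) The coefficient of $\partial^{N-2}$ in $[L,P]$ is $pv_1'$, so $v_1'=0$. For $0\le m\le N-3$, differentiate $m$ times the coefficient of $\partial^m$ in $[L,P]=h$. This gives $N-2$ identities of weight $N$.

Their nonlinear terms are polynomials in $w$. Their linear terms are the coefficients of $\kappa^m$ in
$$\big((\kappa+1)^p-\kappa^p\big)\sum_{i=2}^qv_i^{(N-i)}\kappa^{q-i}-\big((\kappa+1)^q-\kappa^q\big)\sum_{i=2}^pu_i^{(N-i)}\kappa^{p-i}.$$
The two bracketed polynomials have degrees $p-1$ and $q-1$, and they are coprime because $p,q$ are. Their Sylvester matrix is therefore invertible, and we can solve for all $u_i^{(N-i)},v_i^{(N-i)}$.

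(2) The differential part $(L^{l/p})_+$ is monic of order $l$, and its commutator with $L$ has order at most $p-2$. Any differential operator with the latter property has constant leading coefficient. By induction on the order, $P$ is a constant linear combination of the $(L^{l/p})_+$. ∎

Matrix indices $a,b$ run from $0$ to $p-1$. Write $L\psi=\lambda\psi$ as $\Psi_x=U\Psi$, where $\Psi=(\psi^{(a)})_a$. Define $A(\lambda;w)$ by $\big((P\psi)^{(a)}\big)_a=A\Psi$. If $\lambda$ has weight $p$, then $A_{ab}$ is a polynomial in $(\lambda,w)$ of weight $q+a-b\le N-1$. Since $(L-\lambda)P\psi=h\psi$,
$$A_x=[U,A]+hU_\lambda.\tag{2.1}$$
This is the compatibility condition of $Y_x=UY$ and $hY_\lambda=AY$. The **spectral curve** is $\det(y-A(\lambda))=0$. For $h=0$ it is independent of $x$.

Put $\lambda=k^p$, $\omega=e^{2\pi i/p}$, $E=\operatorname{diag}(\omega^b)$ and $W(k)=\big((\omega^bk)^a\big)_{a,b}$. By homogeneity,
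$$W^{-1}UW=kE+O(k^{-1}),\qquad W^{-1}AW=k^qE^q+v_1k^{q-1}E^{q-1}+O(k^{q-2}).$$
The eigenvalues of $E^q$ are distinct. So for bounded $w$ and large $|k|$ there is a matrix $M=W(I+O(k^{-2}))$, with second factor holomorphic in $(1/k,w)$, such that
$$\Lambda:=M^{-1}AM=\operatorname{diag}\big(\mu(\omega^bk)\big),\qquad \mu(k)=k^q+\sum_{l\ge1}m_l(w)k^{q-l}.$$
Each $m_l$ is a polynomial of weight $l$. Since $\operatorname{tr}A$ has no term in $\lambda^{-1}$, we have $m_N=0$. Set
$$X=p\,m_{N-1},\qquad H=p\,m_{N+1}.$$

**Lemma 2.2.** *Along a solution, $m_1,\dots,m_{N-2}$ are constant, $X'=h$, and $H'=hu_2/p$.*

*Proof.* By (2.1),
$$\Lambda_x=[M^{-1}UM-M^{-1}M_x,\Lambda]+hM^{-1}U_\lambda M .$$
Here $M^{-1}U_\lambda M=O(k^{1-p})$ and $M^{-1}M_x=O(k^{-2})$. The off-diagonal part of the identity shows that $M^{-1}UM$ is diagonal up to $O(k^{-2})$. Hence $U$ is diagonalised by a matrix $M(I+O(k^{-3}))$.

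Let $\chi=k-u_2/(pk)+O(k^{-2})$ be the eigenvalue of $U$ near $k$. The diagonal part of the identity now gives
$$\mu_x=h\chi_\lambda+O(k^{-p-2})=\frac hp\,k^{1-p}+\frac{hu_2}{p^2}\,k^{-1-p}+O(k^{-p-2}).$$
Compare coefficients. ∎

Because $m_N=0$, the form $\mu\,d\lambda$ has the primitive
$$S(k)=\frac pNk^N+\sum_{l\ge1,\ l\ne N}\frac{p\,m_l}{N-l}k^{N-l}.$$
Put $\mathbf S(k)=\operatorname{diag}(S(\omega^bk))$.

From now on, $w(x)$ is the state of the solution in Theorem 1. We write $\sigma(x)$ and $H(x)$ for $\sigma(w(x))$ and $H(w(x))$. Translating $x$ does not affect the theorem, so we assume $X(w(x))=x$.

**Rescaling.** For $x_0\in\mathbb C$ and $s>0$, let $w_{x_0,s}(z)$ have components
$$s^{-\operatorname{wt}(w_\beta)}\,w_\beta(x_0+z/s).$$
It is the state of a pair with $h=s^{-N}$. If $Y_\lambda=A(\lambda;w(x_0))Y$, then
$$\widetilde Y(\lambda)=s^{(p-1)/2}\operatorname{diag}(s^{-a})\,Y(s^p\lambda)\tag{2.2}$$
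solves $h\widetilde Y_\lambda=A(\lambda;w_{x_0,s}(0))\widetilde Y$.

## 3. Canonical solutions

This section is classical in nature (Levinson, Sibuya, Jimbo–Miwa–Ueno). We give proofs because we need uniformity in $h$.

Fix finitely many real numbers $\alpha$ such that the sectors $|\arg k-\alpha|\le\pi/(4N)$ cover all directions and
$$\operatorname{Re}\big(ie^{iN\alpha}(\omega^a-\omega^b)\big)\ne0\qquad(a\ne b).\tag{3.1}$$
Put $t=e^{-iN\alpha}k^N$ and
$$\Pi_\alpha(R)=\{k:\ |\arg k-\alpha|<\pi/(2N),\ \operatorname{Re}t>R\}.$$
For every $R$, these sets cover a neighbourhood of infinity.

**Lemma 3.1.** *For every bounded set of states there are $R,C$ with the following property. For $w$ in that set and $0<h\le1$, the system $hY_\lambda=A(\lambda;w)Y$ has a fundamental solution*
$$Y^\alpha=k^{-(p-1)/2}\,W\,G\,e^{\mathbf S/h},\qquad \|G-I\|\le C/|k|\le\tfrac12\quad\text{on }\Pi_\alpha(R).\tag{3.2}$$
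*It is holomorphic in $w$, and it is the only solution of this form with $G\to I$ at infinity in some $\Pi_\alpha(R')$.*

*Proof.* The substitution $Y=k^{-(p-1)/2}MY_1$ gives
$$\partial_kY_1=\big(\mathbf S'/h+J_0/k+O(k^{-2})\big)Y_1,$$
where $J_0=\frac{p-1}2I-kW^{-1}W_k$ is constant with zero diagonal. Also $\mathbf S'=pk^{N-1}E^q+O(k^{N-2})$.

Choose $J$ with $p[E^q,J]=-J_0$ and put $Y_1=(I+hk^{-N}J)Y_2$. This removes the term $J_0/k$. Uniformly in $h$ and $w$, we get
$$\partial_tY_2=(\mathbf S_t/h+\mathcal E)Y_2,\qquad \mathcal E=O(|t|^{-1-1/N}).$$

Write $S_{ab}=\mathbf S_{aa}-\mathbf S_{bb}$. Then $Y_2=G_2e^{\mathbf S/h}$ is a solution provided
$$(G_2)_{ab}(t)=\delta_{ab}+\int_{t\pm i\infty}^te^{(S_{ab}(t)-S_{ab}(t'))/h}(\mathcal EG_2)_{ab}(t')\,dt'.$$
For $a\neq b$ and large $R$, condition (3.1) lets us fix the sign so that the kernel has modulus at most $e^{-c_0|t-t'|}$, with $c_0>0$. For $a=b$, both signs give the same integral by Cauchy's theorem, so we may estimate it using the sign of $\operatorname{Im}t$.

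Thus for bounded holomorphic $G_2$ on $\operatorname{Re}t>R$, each integral is $O(|t|^{-1/N}\sup\|G_2\|)$. For large $R$, the contraction principle gives (3.2) and the holomorphy in $w$.

If $Y^\alpha C_0$ is another such solution, then $e^{\mathbf S/h}C_0e^{-\mathbf S/h}\to I$ at both ends of a vertical $t$-line. By (3.1), $C_0=I$. ∎

By uniqueness, the rescaling (2.2) takes canonical solutions to canonical solutions.

**Lemma 3.2.** *For $h=1$ and $w=w(x)$, the matrices $Y^\alpha(\lambda,x)$ are single-valued and holomorphic on $\mathbb C\times(\mathbb C\setminus\mathcal P)$, and satisfy $Y^\alpha_x=UY^\alpha$. If $Y$ denotes one of them, then*
$$Y=Y^\alpha C_\alpha\tag{3.3}$$
*with $C_\alpha$ independent of $\lambda$ and $x$.*

*Proof.* Single-valuedness and holomorphy follow from Lemma 3.1. Let $\Theta$ be the polynomial part of $\mathbf S$. By Lemma 2.2, $\Theta_x=kE$. Write $Y^\alpha=k^{-(p-1)/2}W(I+g)e^\Theta$. Then $g=O(1/k)$ locally uniformly in $x$, so $g_x=O(1/k)$.

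By (2.1), $Y^\alpha_x-UY^\alpha=Y^\alpha C(x)$ for some matrix $C(x)$. Substitution gives
$$e^\Theta Ce^{-\Theta}=k[g,E]+O(1/k).$$
The right side is bounded, so $C$ is diagonal by (3.1). The diagonal of the right side tends to zero, so $C=0$. Now (3.3) holds because all $Y^\alpha$ solve the same two equations. ∎

## 4. Rigidity of the limiting curve

A **blow-up sequence** is a sequence $(x_j,s_j)$ with $x_j\notin\mathcal P$ and $s_j\to\infty$ such that $w_{x_j,s_j}(0)$ converges to a state $w_\infty$. Its **position** is
$$\xi=X(w_\infty)=\lim x_j/s_j^{N-1}.$$
By Lemma 2.2 and homogeneity, $m_l(w_\infty)=0$ for $l\le N-2$. Hence
$$S(k;w_\infty)=\frac pNk^N+\xi k+O(1/k).\tag{4.1}$$

**Proposition 4.1.** *The series $\mu(k;w_\infty)$ depends only on the position $\xi$. Denoting it by $\mu_\xi$, we have $\mu_0(k)=k^q$.*

*Proof.* Let $\mathcal X=U(p)\backslash GL_p(\mathbb C)$. The distance $d([g],[g'])$ is the Euclidean norm of the vector of logarithms of the singular values of $g'g^{-1}$. In particular, $d([Gg],[g])$ depends only on $G$. Identify $\mathbb R^p$ with the real diagonal matrices. For each $g$, the map $y\mapsto[e^yg]$ embeds $\mathbb R^p$ isometrically in $\mathcal X$.

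Let $\mathcal T$ be the Tits cone of $\mathcal X$. Define isometric embeddings $\iota_\alpha:\mathbb R^p\to\mathcal T$ by letting $\iota_\alpha(y)$ be the ray $t\mapsto[e^{ty}C_\alpha]$. **Neither $\mathcal T$ nor $\iota_\alpha$ depends on the blow-up sequence.**

Given a blow-up sequence, put $h_j=s_j^{-N}$. Let $\mathcal X_*$ be the ultralimit of $(\mathcal X,h_jd,[I])$ along a nonprincipal ultrafilter. The map $\gamma\mapsto(\gamma(1/h_j))_j$ embeds $\mathcal T$ isometrically in $\mathcal X_*$. Its image is complete and geodesic, hence closed and convex by (CAT). We identify $\mathcal T$ with this image.

*Step 1: the limit map.* Let $Y_j$ be the rescaling (2.2) of $Y(\cdot,x_j)$, and set $F(\lambda)=([Y_j(\lambda)])_j$. By (3.2) and (3.3), for some $R$,
$$F(k^p)=\iota_\alpha\big(\operatorname{Re}\mathbf S(k;w_\infty)\big),\qquad k\in\Pi_\alpha(R).\tag{4.2}$$
Indeed, for fixed $k$ the factors to the left of the exponential in (3.2) are bounded with bounded inverses, so they disappear in the limit.

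On compact sets, Gronwall's inequality gives
$$h_jd([Y_j(\lambda)],[Y_j(\lambda')])\le C|\lambda-\lambda'|.$$
So $F:\mathbb C\to\mathcal X_*$ is well defined and continuous.

*Step 2: local form.* Let $\lambda_0$ be a point where $A(\lambda_0;w_\infty)$ has distinct eigenvalues. This excludes only finitely many points. We claim that near $\lambda_0$,
$$F=\iota\circ y,\quad\text{with }\iota:\mathbb R^p\to\mathcal X_*\text{ an isometric embedding and }y\text{ harmonic}.\tag{4.3}$$

Near $\lambda_0$ and for large $j$, write $A(\lambda;w_{x_j,s_j}(0))=M_j\Lambda_jM_j^{-1}$, with $\Lambda_j$ diagonal and $M_j^{\pm1},\Lambda_j$ holomorphic and convergent. Put
$$\Phi_j=\int_{\lambda_0}^\lambda\Lambda_j,\qquad \varphi_{ab}=(\Phi_j)_{aa}-(\Phi_j)_{bb}.$$
Take a closed disc $D$ about $\lambda_0$ of small radius $r$, independent of $j$. For $a\ne b$, the function $\varphi_{ab}$ maps $D$ conformally onto a convex set, and $|\varphi_{ab}'|$ varies on $D$ by a factor at most $2$.

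Let $\lambda_{ab}\in D$ maximise $\operatorname{Re}\varphi_{ab}$ for $a\neq b$, and let $\lambda_{aa}=\lambda_0$. Consider
$$G_{ab}(\lambda)=\delta_{ab}-\int_{\lambda_{ab}}^\lambda e^{(\varphi_{ab}(\lambda)-\varphi_{ab}(\lambda'))/h_j}(M_j^{-1}M_j'G)_{ab}(\lambda')\,d\lambda'.$$
For $a\ne b$, integrate along the preimage under $\varphi_{ab}$ of a segment. For $a=b$, integrate along a segment. The paths have length at most $4r$, and the kernels have modulus at most $1$.

For small $r$, contraction therefore gives a solution $G_j$ with $\|G_j-I\|\le\frac12$. Then $M_jG_je^{\Phi_j/h_j}$ is a fundamental solution, so $Y_j=M_jG_je^{\Phi_j/h_j}g_j$ with $g_j$ constant. This proves (4.3), with $\iota(y)=([e^{y/h_j}g_j])_j$ and $y=\lim\operatorname{Re}\Phi_j$.

*Step 3: $F$ takes values in $\mathcal T$.* A continuous convex function of a harmonic vector is subharmonic, by Jensen's inequality. By (4.3) and (CAT), $\operatorname{dist}(F,\mathcal T)$ is subharmonic off a finite set. Being continuous, it is subharmonic everywhere. It vanishes near infinity by (4.2), so it vanishes identically.

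*Step 4: comparison.* Take a second blow-up sequence with the same position, with limit state $\widetilde w_\infty$ and map $\widetilde F$. By Step 3, both maps take values in the same space $\mathcal T$, so we may define $\delta=d_{\mathcal T}(F,\widetilde F)$.

Off a finite set, write locally $F=\iota\circ y$ and $\widetilde F=\tilde\iota\circ\tilde y$. The function $d_{\mathcal T}(\iota(\cdot),\tilde\iota(\cdot))$ is continuous and convex on the closed convex set $\iota^{-1}(\mathcal T)\times\tilde\iota^{-1}(\mathcal T)$. As in Step 3, $\delta$ is subharmonic on $\mathbb C$.

By (4.1) and (4.2), for large $k$,
$$\delta(k^p)=\big|\operatorname{Re}\big(\mathbf S(k;w_\infty)-\mathbf S(k;\widetilde w_\infty)\big)\big|=O(1/k).$$
The maximum principle gives $\delta\equiv0$. Thus the two series $S$ coincide, and so do the two series $\mu$.

Finally, a constant sequence $x_j$ with $s_j\to\infty$ has position $0$ and $w_\infty=0$. Hence $\mu_0=k^q$. ∎

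## 5. The iteration

Proposition 4.1 controls the curve only relative to the unknown size of the state. We now feed it into the nonlinear equation.

**Lemma 5.1.** *For a blow-up sequence, $w_j=w_{x_j,s_j}$ converges to the state $w_\infty(z)$ of a commuting pair that is meromorphic in $\mathbb C$. The convergence is locally uniform off the poles of $w_\infty$, and $\mu(k;w_\infty(z))=\mu_\xi(k)$.*

*Proof.* By Lemma 2.1(1), $w_j$ converges near $0$ to a solution of $w'=f(w)$. The limit is the state of a pair with $[L,P]=\lim h_j=0$. It extends meromorphically by (SW) and Lemma 2.1(2).

Continuous dependence on initial data and on $h$ propagates the convergence along every path that avoids the poles of $w_\infty$. The spectral curve of the limit is constant in $z$ by (2.1). ∎

The next fact is known from the theory of rational solutions (Adler–Moser, Krichever; see [SW]). We include a proof.

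**Lemma 5.2.** *If a meromorphic commuting pair has $\mu=k^q$, then its state is rational and vanishes at infinity.*

*Proof.* Work on a small disc about a regular point, say $z=0$. Let $\Psi(z,k)$ solve $\Psi_z=U\Psi$, where $\Psi(0,k)$ is a nonzero column of the adjugate of $k^q-A(k^p;w(0))$. Then $\Psi$ is entire in $k$, and $A\Psi=k^q\Psi$ by (2.1).

For large $k$, $\Psi$ is a nonzero multiple of the first column of $M$. Its first entry $\psi$ therefore satisfies $\psi_z/\psi=k+O(1/k)$, so
$$e^{-kz}\psi(z,k)=\psi(0,k)\big(1+O(1/k)\big).$$
By Liouville's theorem, this is a polynomial in $k$ with constant leading coefficient. After normalisation, $\psi=Qe^{kz}$ for a monic differential operator $Q$, and
$$LQ=Q\partial^p,\qquad PQ=Q\partial^q.$$

Thus $\ker Q$ is invariant under $\partial^p$ and $\partial^q$. Decompose it as $\mathcal V_0\oplus\mathcal V_1$, with $\partial^p$ nilpotent on $\mathcal V_0$ and invertible on $\mathcal V_1$. Choose positive integers $l,l'$ with $l'q=lp+1$. Then
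$$\partial\mathcal V_1=\partial^{lp+1}\mathcal V_1=\partial^{l'q}\mathcal V_1\subset\mathcal V_1 .$$
So $\mathcal V_1$ is the kernel of a monic constant-coefficient operator $Q_1$. Hence $Q=Q_0Q_1$, where $\ker Q_0=Q_1\mathcal V_0$ consists of polynomials.

By the Wronskian formula and Fuchs's criterion at infinity, the non-leading coefficients of $Q_0$ are rational and vanish at infinity. Comparing coefficients in $LQ_0=Q_0\partial^p$ and $PQ_0=Q_0\partial^q$ gives the same for $L$ and $P$. ∎

**Proposition 5.3.** *There are $K,B>0$ with the following property. If $x\notin\mathcal P$ and $\sigma(x)\ge K\langle x\rangle$, then the disc $D(x,B/\sigma(x))$ contains both a pole and a regular point $x'$ with $\sigma(x')\le\sigma(x)/2$.*

*Proof.* Otherwise, choose $x_j$ violating the statement with $K=B=j$, and put $s_j=\sigma(x_j)$. A subsequence is a blow-up sequence with position $0$ and $\sigma(w_\infty(0))=1$.

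By Proposition 4.1 and Lemmas 5.1 and 5.2, $w_\infty$ is a nonzero rational function vanishing at infinity. So it has a regular point $z_1$ with $\sigma(w_\infty(z_1))<1/2$, and it has a pole $z_2$.

For large $j$ we get $\sigma(w_j(z_1))<1/2$. Also $w_j$ has a pole near $z_2$, since otherwise the maximum principle would make $w_\infty$ bounded there. This contradicts the choice of $x_j$. ∎

In particular,
$$\sigma(x)\le\max\{K\langle x\rangle,\ B/\operatorname{dist}(x,\mathcal P)\},\tag{5.1}$$
which proves **Theorem 1(a)**.

**Corollary 5.4.** *Let $K_1=\max(2K,4B)$. Every disc $D_x=D(x,1/\langle x\rangle)$ contains a regular point where $\sigma\le K_1\langle x\rangle$.*

*Proof.* On $D_x$ we have $\langle\cdot\rangle\le2\langle x\rangle$. Start at a regular point $x^{(0)}$ with $|x^{(0)}-x|<1/(2\langle x\rangle)$. As long as $\sigma(x^{(l)})>K_1\langle x\rangle$, use Proposition 5.3 to move to a point $x^{(l+1)}$ where the size is at most half as large. The total displacement is at most
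$$\sum_{m=0}^l\frac B{\sigma(x^{(m)})}\le\frac{2B}{\sigma(x^{(l)})}<\frac1{2\langle x\rangle}.$$
So the iteration stays in $D_x$. It terminates because the size halves at each step. ∎

**Proof of Theorem 1(b).** Let $x_j\to\infty$, $x_j/|x_j|\to\xi$ and $s_j=\langle x_j\rangle$. Choose $x_j'\in D_{x_j}$ by Corollary 5.4. Along a subsequence, $(x_j',s_j)$ is a blow-up sequence with position $\xi$, and $s_j(x_j'-x_j)$ converges. By Lemma 5.1, $w_{x_j,s_j}$ converges, off the poles of its limit, to the state of a commuting pair with $\mu=\mu_\xi$.

Write $m_l(\xi)$ for the coefficients of $\mu_\xi$, where $|\xi|=1$. To prove continuity, fix $l$ and let $\xi_j\to\xi$. By the preceding paragraph, we can choose $x_j,x_j',s_j$ as above with
$$|x_j|\ge j,\qquad \big|x_j/|x_j|-\xi_j\big|\le1/j,\qquad |m_l(w_{x_j',s_j}(0))-m_l(\xi_j)|\le1/j .$$
These states have size at most $K_1$, and every convergent subsequence has position $\xi$. Hence $m_l(\xi_j)\to m_l(\xi)$. The coefficients of the spectral curve are polynomials in finitely many $m_l$, so they are continuous too. ∎

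## 6. The tau function and its zeros

**Lemma 6.1.** *At every $x_*\in\mathcal P$, the function $H$ has a simple pole whose residue $\nu(x_*)$ is a positive integer.*

*Proof.* The argument with exponents is familiar for commuting operators, for example from work of Weikard.

By (5.1), $x_*$ is a regular singular point of $L$, hence of every power $L^m$. Consider the Taylor coefficients in $\lambda$, of orders less than $m$, of the first row of $Y(\lambda,x)$. They form a basis of $\ker L^m$. They are single-valued by Lemma 3.2, so they are meromorphic at $x_*$.

Choosing a basis with distinct orders at $x_*$ shows that the $mp$ exponents of $L^m$ are distinct integers. If $e_b$ are the exponents of $L$, those of $L^m$ are $e_b+lp$ with $0\le l<m$. Since $m$ is arbitrary, the $e_b$ are incongruent modulo $p$. Relabel them so that $e_b=b+pn_b$ with $n_b\in\mathbb Z$.

Put $\nu=-\lim_{x\to x_*}(x-x_*)^2u_2/p$. The indicial polynomial of $L$ is
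$$e(e-1)\cdots(e-p+1)-p\nu\,e^{p-2}+(\text{terms of degree}<p-2).$$
Comparing the first two power sums of its roots gives $\sum n_b=0$ and
$$\nu=\sum_b b\,n_b+\frac p2\sum_bn_b^2=\sum_bn_b\Big(b-\frac{p-1}2+\frac p2n_b\Big).$$
The first expression is an integer, because $\sum n_b^2$ is even. In the second, every term with $n_b\ne0$ is positive.

If all $n_b$ vanished, $\ker L$ would have a holomorphic basis with nonzero Wronskian at $x_*$. Then $L$, and by Lemma 2.1(2) also $P$, would be holomorphic at $x_*$. Hence $\nu\ge1$. Since $H$ is meromorphic and $H'=u_2/p$, the lemma follows. ∎

Therefore $\tau=\exp\int H\,dx$ is entire, has zero set $\mathcal P$, and satisfies $u_2=p(\log\tau)''$. Define
$$\eta(x)=p\,|x|^{\rho-1}m_{N+1}(x/|x|),\qquad \eta(0)=0.$$
This function is continuous. Note that $\rho-1=(N+1)/(N-1)$.

**Lemma 6.2.** *The number of zeros of $\tau$ in $D_x$, with multiplicity, is bounded independently of $x$. The mean of $|H-\eta|$ over $D_x$ is $o(|x|^{\rho-1})$ as $x\to\infty$.*

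*Proof.* It suffices to prove both claims along a subsequence of any sequence $x_j\to\infty$. By Theorem 1(b), assume that $x_j/|x_j|\to\xi$ and $w_j=w_{x_j,\langle x_j\rangle}\to w_\infty$. Choose $R>1$ such that $w_\infty$ has no pole on $|z|=R$. The convergence is then uniform near this circle.

Let $u_{2,j}$ be the $u_2$-component of $w_j$. The number of rescaled zeros of $\tau$ in $|z|<R$ is
$$-\frac1{2\pi ip}\oint_{|z|=R}z\,u_{2,j}(z)\,dz .$$
This converges, which proves the first claim.

The principal parts of $H(w_j(z))$ in $|z|<R$ have the form $h_j\nu/(z-z_*)$. Since $\sum\nu$ is bounded, their sum is $O(h_j)$, both on the circle and in $L^1(|z|<1)$. After subtracting them we obtain a holomorphic function that tends to $\eta(\xi)$ uniformly on the circle, hence in the disc.

Thus $H(w_j)\to\eta(\xi)$ in $L^1(|z|<1)$. Scaling back and using the continuity of $\eta$ gives the second claim. ∎

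The annulus $r/2\le|x|\le r$ is covered by $O(r^{2+2/(N-1)})=O(r^\rho)$ discs $D_x$, of total area $O(r^2)$. Summing over dyadic annuli gives
$$Z(r)=O(r^\rho),\qquad \iint_{|x|<r}|H-\eta|=o(r^{\rho+1}).\tag{6.1}$$

Put $V_r(\xi)=r^{-\rho}\log|\tau(r\xi)|$. By (6.1),
$$2\partial_\xi V_r=r^{1-\rho}H(r\xi)\longrightarrow\eta\quad\text{in }L^1_{\rm loc}.$$
By the Poincaré inequality, there are constants $c_r$ such that $V_r-c_r\to V$ in $L^1_{\rm loc}$, where $V$ is real and $2\partial_\xi V=\eta$. So $V$ is $C^1$. Normalising $V(0)=0$ and integrating along rays gives
$$V(\xi)=\rho^{-1}\operatorname{Re}\big(\xi\,\eta(\xi)\big).$$

By Jensen's formula and (6.1), the mean of $V_r$ over $|\xi|<\varepsilon$ is $O(\varepsilon^\rho)+o(1)$ as $r\to\infty$. The mean of $V$ is $O(\varepsilon^\rho)$. Letting $\varepsilon\to0$ shows that $c_r\to0$.

Hence $V_r\to V$, the function $V$ is subharmonic, and the measures $\Delta V_r/2\pi$ converge to $\Delta V/2\pi$. By homogeneity, the limit gives no mass to the unit circle. Therefore
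$$\frac{Z(r)}{r^\rho}\longrightarrow c=\frac\rho{2\pi}\int_0^{2\pi}V(e^{i\phi})\,d\phi .$$

## 7. Positivity of $c$

Suppose that $c=0$, and fix $\xi$ with $|\xi|=1$. For each fixed $j$ and large $r$, the region
$$r<|x|<2r,\qquad \big|x/|x|-\xi\big|<1/j$$
contains at least a constant times $r^\rho$ disjoint discs $D(x,j/\langle x\rangle)$. It contains only $o(r^\rho)$ poles. So there are $x_j\to\infty$ with $x_j/|x_j|\to\xi$ such that $D(x_j,j/\langle x_j\rangle)$ is free of poles.

By (5.1), the limit given by Theorem 1(b) is bounded, hence constant. Thus **every $\mu_\xi$ with $|\xi|=1$ comes from a pair with constant coefficients.** We show that this is impossible.

Regard a constant pair as polynomials $L(\kappa),P(\kappa)$. Then
$$L(\kappa)=k^p,\qquad P(\kappa)=\mu(k),\qquad \kappa=k+O(1/k).$$
If $m_1=\dots=m_{N-2}=0$, then
$$pLP'-qL'P=L'(\kappa)\big(k\mu'(k)-q\mu(k)\big)=-(N-1)X.\tag{7.1}$$
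The first equality is the chain rule. The second holds because the left side is a polynomial in $\kappa$ and the middle expression tends to $-(N-1)X$.

If also $X=0$, then $\mu=k^q$ and $P^p=L^q$. Coprimality and the absence of a $\kappa^{p-1}$ term in $L$ force $L=\kappa^p$ and $P=\kappa^q$. So on the space of constant pairs, the weighted homogeneous polynomial map $(m_1,\dots,m_{N-1})$ vanishes only at the origin. Its fibres are therefore bounded algebraic sets, hence finite.

Let $|\zeta|=1$, and take a constant pair realising $\mu_{\zeta^{N-1}}$. Multiplying each coefficient of weight $i$ by $\zeta^{-i}$ puts it in the fibre over $(0,\dots,0,1/p)$. So for each $l$, the continuous function
$$\zeta\mapsto\zeta^{-l}m_l(\zeta^{N-1})$$
takes finitely many values, and is constant. Taking $\zeta=e^{2\pi i/(N-1)}$ shows that $m_l(1)=0$ unless $N-1$ divides $l$.

For a constant pair realising $\mu_1$, identity (7.1) now gives
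$$\frac{d\kappa}{dk}=\frac{pk^{p-1}}{L'(\kappa)}=\frac p{N-1}\sum_l l\,m_l(1)\,k^{N-1-l}=1+O(k^{1-N}).$$
Hence $\kappa=k+O(k^{2-N})$, and $L(\kappa)=\kappa^p+O(\kappa^{1-q})$. Since $q\ge2$, this forces $L=\kappa^p$ and $\kappa=k$. But then the polynomial $P(k)=\mu_1(k)$ contains the term $k^{1-p}/p$, which is absurd.

Thus $c>0$, and **Theorem 1(c)** is proved.

## 8. Completion of the proofs

**Proof of Theorem 1(d).** By (c) and subharmonicity, $\log\max_{|x|=r}|\tau|=O(r^\rho)$. The lemma on the logarithmic derivative shows that the proximity function of $u_2$ is $O(\log r)$.

The function $u_2$ has a double pole at each zero of $\tau$, and these zeros have bounded multiplicity by Lemma 6.2. Since $Z(r)\sim cr^\rho$, we get $T(r,u_2)\asymp r^\rho$.

For general $i$, (5.1) shows that the poles of $u_i$ have order at most $i$, and that on $|x|=r\geq 2$,
$$\log^+|u_i(x)|\le C\log r+i\sum_{x_*\in\mathcal P,\ |x_*|\le r+1}\log^+\frac1{|x-x_*|}.$$
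Each summand has bounded mean over the circle. Hence $T(r,u_i)=O(r^\rho)$. ∎

**Proof of Theorem 2.** Let $L=\partial^2+u$ and $P=(L^{n+1/2})_++\sum_lt_l(L^{l+1/2})_+$. The identity $[(L^{l+1/2})_+,L]=2\mathcal R_l[u]'$ and (1.1) give $[L,P]=1$. Theorem 1 applies with $(p,q)=(2,2n+1)$, for which $\rho=(2n+3)/(n+1)$.

It remains to prove finiteness. For $p=2$, the space $\mathcal X$ is the product of a line and hyperbolic 3-space. So $\mathcal T$ is the product of a line and a star of half-lines indexed by $\mathbb{CP}^1$. Every bijection of $\mathbb{CP}^1$ induces an isometry of $\mathcal T$.

The point $\iota_\alpha(y_0,y_1)$ has line coordinate $(y_0+y_1)/\sqrt2$. In the star, it lies at distance $|y_0-y_1|/\sqrt2$ along the half-line indexed by the row of $C_\alpha$ that corresponds to the larger $y_b$.

Partition the finite indexed family of all rows of all $C_\alpha$ according to proportionality. If two solutions, with any parameters $t_l$, give the same partition, then an isometry of $\mathcal T$ carries the maps $\iota_\alpha$ of one to those of the other. Formula (4.1) does not involve the $t_l$, so Step 4 of Proposition 4.1 applies to one blow-up sequence from each solution.

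The two solutions therefore have the same $\mu_\xi$, the same $\eta$ and the same $V$. There are only finitely many partitions. ∎
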